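# Exact sampling of Euler tours of undirected graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give an algorithm that returns an exactly uniform Euler tour of any connected undirected Eulerian multigraph with $n$ vertices and $m$ edges. Its expected running time is $O(m+H)$, where $H$ is the expected number of steps Wilson's algorithm takes to draw a spanning tree of the same graph. This is linear on every expander and $O(mn)$ in the worst case. The algorithm follows a random trail, erases the loop formed at the $i$th eligible return to a vertex with probability $1/(2i)$, and then makes one repair pass. The same run yields an unbiased estimate of the logarithm of the number of Euler tours, with variance at most $2n$. This gives an approximate counting algorithm with expected time $O(n(m+H)\varepsilon^{-2})$. The proof rests on an identity for random pairings and on a form of Ohm's law for transition systems.

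## 1 Introduction

### 1.1 Background

Let $G=(V,E)$ be a connected undirected multigraph with $n$ vertices and $m\ge1$ edges, in which every degree $d_v$ is even. A *pairing* at $v$ is a perfect matching of the $d_v$ edge-ends at $v$. A *transition system* consists of one pairing at each vertex, and it divides $E$ into closed trails, which we call *circuits*. We identify Euler tours that differ by rotation or reversal. The set $ET(G)$ of Euler tours is then the set of transition systems with a single circuit.

For directed graphs, Euler tours are governed by the BEST theorem.

**Theorem 1** ([17, 18]). *A connected digraph in which each vertex $v$ has in-degree and out-degree $k_v\geq1$ has $\tau_r\prod_v(k_v-1)!$ Euler tours, where $\tau_r$ is the number of arborescences directed towards any fixed vertex $r$.*

Directed Euler tours can therefore be counted by a determinant. They can also be sampled exactly [11], for example with Wilson's loop-erased random walk [19]. Faster approximate samplers for digraphs have recently been given by Anari [1] and Gao [7].

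For undirected graphs, exact counting is #P-complete [2], and approximate counting was a long-standing open problem [8]. It was settled in 2026 by Chen and Liu [3], as a consequence of their approximation scheme for common bases of two matroids. That scheme combines Markov chains with convex programming. It takes time $\widetilde O(N^{13}\varepsilon^{-2})$ on a ground set of size $N$, and its samples are approximately uniform. There are general methods for converting sufficiently accurate approximate samplers into exact ones [9], but they inherit the cost of the sampler they are given.

In this paper we show that an undirected Euler tour can be sampled exactly at the cost of one run of Wilson's algorithm. Fix a root $r\in V$, write $R(v,r)$ for effective resistance with unit resistors, and put

$$H=\sum_{v\in V}d_v\,R(v,r). \tag{1}$$

This is the expected number of random walk steps in Wilson's algorithm [14, 19], and $H\le 2mn$. Theorem 4 gives an exactly uniform Euler tour in expected time $O(m+H)$. Theorems 5 and 6 give the counting results stated in the abstract.

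The existence of a polynomial-time approximation scheme is due to [3]. Our contributions are the direct exact sampler, its running time, and the estimator. We do not obtain a deterministic counting algorithm, nor nearly linear time on all graphs.

### 1.2 Naïve algorithms

The simplest exact sampler draws a random transition system and starts again unless it is an Euler tour. McKay and Robinson [15] studied this on complete graphs. Creed and Cryan [4] proved that it takes expected polynomial time on almost every $d$-in/$d$-out digraph. On other graphs its success probability can be exponentially small. We modify it so that a failure discards only part of the work.

Until Section 4 we assume that $G$ has no loops, so that a pairing is a matching of edges. Number the vertices in breadth-first order from $r$. Each $v\ne r$ then has a *parent edge* leading to a vertex with a smaller number.

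The first stage, shown in Figure 1, follows random trails and reveals partial pairings $P(v)$ as it goes. A vertex is *open* from the time it is marked until the trail reaches a vertex that was marked earlier. Only a return to an open vertex can cause an erasure. The counter $b(v)$ is needed only for counting.

```
Algorithm EXPLORE⟨G, r⟩
mark r
while some vertex is unmarked do                        (one round)
    declare all marked vertices old
    v := least unmarked vertex;  e := parent edge of v
    while v is not old do                    (the trail enters v by e)
        if v is unmarked then
            mark v and declare it open
            h(v) := e;  P(v) := ∅;  i(v) := 0;  b(v) := 0
        else
            close every vertex marked later than v
            if v is open then
                i(v) := i(v) + 1
                with probability 1/(2 i(v)) do             (erasure)
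                    unmark every vertex marked later than v
                    e := h(v);  P(v) := ∅;  i(v) := 0;  b(v) := b(v) + 1
        choose f ≠ e uniformly among the edges at v unpaired in P(v)
        add {e, f} to P(v)
        e := f;  v := the other end of f                   (one step)
```

Figure 1: **Algorithm** EXPLORE

The second stage needs some terminology. For $U\subseteq V\setminus\{r\}$, let $\partial U$ be the set of edges with exactly one end in $U$. A *system on $U$* is a choice of a pairing at each vertex of $U$. It is *acyclic* if it forms no circuit lying inside $U$. An acyclic system divides the edges meeting $U$ into *strands*. Each strand enters $U$ by one edge of $\partial U$ and leaves by another.

Suppose that $T$ is an acyclic system on $U$ and that $v\notin U$. Two edges at $v$ form a *returning pair* if they are the first and last edges of a strand of $T$. The other edges at $v$ are *free*.

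A pairing $P$ at $v$, together with the returning pairs, forms cycles and paths. The paths join the free edges in pairs, and we write $\overline P$ for this pairing of the free edges. To *insert* a returning pair $\{a,a'\}$ into a pairing $Q$ is to replace one pair $\{g,g'\}$ of $Q$ either by $\{g,a\},\{a',g'\}$ or by $\{g,a'\},\{a,g'\}$. A *random insertion* chooses uniformly among these $2|Q|$ possibilities.

```
Algorithm REPAIR
T := the empty system
for each v ≠ r, from the last marked to the first, do
    complete P(v) to a pairing P at v, uniformly at random
    find the returning pairs and free edges at v with respect to T
    Q := the pairing of the free edges induced by P
    insert the returning pairs into Q at random, one at a time
    add Q to T as the pairing at v
at r, let Q consist of one returning pair, and insert the others at random
add Q to T and return T
```

Figure 2: **Algorithm** REPAIR

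### 1.3 Our proof

In Section 2 we view the two stages as nested rejection sampling, with one level for each vertex. The difficulty is that a trail leaving $v$ discovers only some of the returning pairs at $v$, whereas the correct acceptance probability depends on all of them. Lemma 1 shows that the erasure probabilities $1/(2i)$ compensate for this exactly.

In Section 3 we compute the expected number of attempts at each vertex, as a ratio of two probabilities. We bound this ratio by an effective resistance, by orienting the strands and applying Theorem 1. Section 4 contains the algorithmic results.

Several ingredients come from earlier work.

- Huber [10] interpreted Wilson's algorithm as recursive rejection sampling, and our recursion is of that kind.
- Kassel and Kenyon [12] erase loops with a probability less than one in order to sample cycle-rooted spanning forests.
- The construction of a pairing by insertions is a version of the Chinese restaurant process [16].
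- Lemma 3 is the analogue of the Green's function formula for the cost of Wilson's algorithm [14].
- The stack of open vertices resembles the one used in path-based depth-first search [6].

## 2 Distribution of the output

Throughout, $U$ is a subset of $V\setminus\{r\}$, and $U-v$ means $U\setminus\{v\}$. Let $\Omega(U)$ be the set of acyclic systems on $U$. Let $F(U)$ be the probability that a uniformly random system on $U$ is acyclic, with $F(\emptyset)=1$. The restriction of an Euler tour to $U$ is acyclic, so $F(U)>0$.

We begin with a lemma about a single vertex. Define

$$\alpha_i=\prod_{j=1}^{i}\Bigl(1-\frac1{2j}\Bigr),\qquad 
\phi(d,x)=\prod_{s=x/2}^{d/2-1}\frac{2s}{2s+1},$$

where $i\ge0$, and $d\ge2$ and $0\le x\le d$ are even. Since $2s/(2s+1)\ge s/(s+1)$, we have

$$\phi(d,x)\ge x/d. \tag{2}$$

**Lemma 1.** *Suppose that $d$ edges are divided into $x$ free edges and $(d-x)/2$ returning pairs. Let $P$ be a uniformly random pairing of the $d$ edges. Call $P$ good if it forms no cycle with the returning pairs.*

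1. *The probability that $P$ is good is $\phi(d,x)$.*
2. *If $x>0$, then $\overline P$ is uniform. Moreover, a uniformly random good pairing is obtained by taking a uniform pairing of the free edges and inserting the returning pairs at random. The insertions do not change the induced pairing of the free edges.*
3. *Let $h$ be a free edge, and let $I$ be the number of returning pairs on the path starting at $h$. Then $\mathbb E[\alpha_I\mid\overline P\,]=\phi(d,x)$.*

*Proof.* Start with a pairing of the free edges, and add the returning pairs in a fixed order. When the current pairing has $s$ pairs, allow $2s+1$ options: the new returning pair either becomes a pair of the pairing, or is inserted in one of $2s$ ways. Each step can be undone uniquely, so every pairing of the $d$ edges arises exactly once. Independent uniform choices therefore produce $P$.

No step changes the induced pairing of the free edges, and no step destroys a cycle. A new cycle appears exactly when the first option is taken. This proves parts 1 and 2.

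For part 3, suppose that the path from $h$ currently contains $i$ returning pairs. It then contains $i+1$ pairs of the current pairing, so the next returning pair is inserted into it with probability $2(i+1)/(2s+1)$. In that case $\alpha_i$ is replaced by $\alpha_{i+1}$. The conditional expectation of the new value is

$$\alpha_i\Bigl(1-\frac{2(i+1)}{2s+1}\cdot\frac1{2(i+1)}\Bigr)=\alpha_i\,\frac{2s}{2s+1}.$$

The initial value is $\alpha_0=1$, whatever the initial pairing. Multiplying over $s$ gives the result. $\square$

For $v\in U$ and $T'\in\Omega(U-v)$, let $x_v(T')$ be the number of free edges at $v$. A system on $U$ is acyclic if and only if its restriction to $U-v$ is acyclic and its pairing at $v$ is good. Hence

$$\frac{F(U)}{F(U-v)}=\mathbb E\bigl[\phi(d_v,x_v(T'))\bigr],\qquad T'\text{ uniform in }\Omega(U-v). \tag{3}$$

To analyse the algorithm by induction, we need a sampler that can reveal strands on request.

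A *client* for $U$ is a possibly randomised procedure that makes an adaptive sequence of queries and then either *quits* or *requests the output*. Each query is an edge of $\partial U$ that has not appeared in an earlier query or answer. The *ideal server* for $U$ draws a uniform $T\in\Omega(U)$ in advance. It answers a query $e$ with the last edge of the strand that starts with $e$, and its output is $T$.

We define a second server, $\mathcal S(U)$, recursively. The server $\mathcal S(\emptyset)$ outputs the empty system. For nonempty $U$ it behaves as follows.

**First query.** Let $h$ be the first query, and let $v$ be its end in $U$. We call $v$ the *pivot*. The server performs independent *trials* until one is accepted.

In a trial it starts a new copy of $\mathcal S(U-v)$, the *inner server*, and draws a uniform pairing $P$ at $v$. It then traces the trail that begins with $h$, using $P$ to cross $v$ and querying the inner server to cross $U-v$. An arrival at $v$ from $U-v$ is a *return*. At the $i$th return the trial is rejected with probability $1/(2i)$, in which case the server quits the inner server. If the trail leaves $U$, the trial is accepted, and the last edge of the trail is the answer.

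**Later queries.** These are traced using the pairing $P$ and the inner server of the accepted trial. There are no further rejections at $v$.

**Output.** If there has been no query, the server first queries itself with the parent edge of the least vertex of $U$. This edge belongs to $\partial U$. The server then obtains the output $T'$ of the inner server and computes $\overline P$ with respect to $T'$. It inserts the returning pairs into $\overline P$ at random, and outputs $T'$ together with the resulting pairing at $v$.

**Theorem 2.** *For every client, $\mathcal S(U)$ terminates almost surely, and the joint distribution of the queries, answers and output is the same as with the ideal server. A trial with pivot $v$ is accepted with probability $F(U)/F(U-v)$.*

*Proof.* We use induction on $|U|$. We may fix the client's own random choices, and we may assume that it begins with a query $h$, with pivot $v$.

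Consider one trial, together with everything that follows it if it is accepted. This is a client for $U-v$. By induction, we may therefore replace each inner server by an ideal one, holding a uniform $T'\in\Omega(U-v)$.

The edge $h$ leads out of $U$, so it is free at $v$. Given $T'$ and $P$, the trial is accepted with probability $\alpha_I$, in the notation of Lemma 1. By part 3 of that lemma, given $T'$ and $\overline P$ it is accepted with probability $\phi(d_v,x_v(T'))$. Equation (3) now gives the stated acceptance probability, which is positive.

In the accepted trial, $T'$ thus has probability proportional to $\phi(d_v,x_v(T'))$. By part 1 of the lemma, this is proportional to the number of good pairings at $v$. Given $T'$, the pairing $\overline P$ is still uniform.

The random insertions may be performed immediately on acceptance, since the client does not influence them. By part 2 of the lemma, they produce a uniform good pairing at $v$. The resulting system $T$ is therefore uniform in $\Omega(U)$.

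Finally, the way in which the edges of $\partial U$ are joined depends only on $T'$ and $\overline P$, and the insertions preserve both. So every answer, including the first, is the answer that $T$ gives. $\square$

**Lemma 2.** *EXPLORE, followed by the main loop of REPAIR, is an implementation of $\mathcal S(V-r)$ serving a client that immediately requests the output.*

*Proof.* At any time, the servers that have received a query and have not been discarded form a chain $\mathcal S(U_1),\dots,\mathcal S(U_s)$. If their pivots are $v_1,\dots,v_s$, then $U_1=V-r$ and $U_{j+1}=U_j-v_j$. These pivots are the marked vertices other than $r$, in order of marking.

The nested queries all trace a single trail. When this trail enters an unmarked vertex, the server for $U_{s+1}$ receives its first query, and that vertex becomes its pivot. Revealing each pairing $P$ one pair at a time, as it is needed, gives the choices of $f$ in Figure 1.

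The first query to $\mathcal S(U_j)$ remains unanswered until the trail leaves $U_j$, that is, until it reaches a vertex marked before $v_j$. This is the period during which $v_j$ is open and not old. Arrivals at $v_j$ during this period are the returns of the current trial. A rejection discards the servers further down the chain and restarts from $h(v_j)$, which is the erasure in Figure 1.

The request for output passes down the chain until it reaches a server that has had no query. If its vertex set is nonempty, that server queries itself. This is a new round, and it ends when the trail reaches an old vertex. Once every vertex is marked, the outputs are assembled from the innermost server outwards, as in Figure 2. $\square$

Write $(d-1)!!=1\cdot3\cdots(d-1)$ and $(d-2)!!=2\cdot4\cdots(d-2)$ for even $d$, with $0!!=1$.

**Corollary 1.** *EXPLORE followed by REPAIR returns a uniformly random element of $ET(G)$. Moreover,*

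$$|ET(G)|=C\cdot F(V-r),\qquad\text{where } C=(d_r-2)!!\prod_{v\ne r}(d_v-1)!!. \tag{4}$$

*Proof.* By Theorem 2 and Lemma 2, the main loop of REPAIR produces a uniform $T\in\Omega(V-r)$. All the edges at $r$ lie in returning pairs. By the construction in Lemma 1, the pairings at $r$ that give a single circuit are obtained, once each, by starting with one fixed returning pair and inserting the others. There are $(d_r-2)!!$ of them for every $T$, and REPAIR chooses one uniformly. Every Euler tour arises from exactly one $T$ in this way. $\square$

## 3 Expected length of the walk

Charging each rejected trial for a complete run of its inner server would give an exponential bound. Instead we calculate the expected number of trials exactly.

Let $\mathcal C$ be a client for $U$, and let $w\in U$. Draw a uniform system from $\Omega(U-w)$, and answer the queries of $\mathcal C$ by following its strands. Stop and declare *success* as soon as one of these trails reaches $w$, or $\mathcal C$ requests the output. A query at an edge incident with $w$ counts as reaching $w$. Let $q(U,\mathcal C)$ be the probability of success.

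**Lemma 3.** *When $\mathcal S(U)$ serves $\mathcal C$, the expected number of trials with pivot $w$, over all levels of the recursion and including discarded work, is*

$$\frac{F(U-w)}{F(U)}\;q(U,\mathcal C).$$

*Proof.* We use induction on $|U|$. Both quantities are averages over the client's own random choices, so we may fix these choices.

If $\mathcal C$ quits immediately, both quantities are zero. If it immediately requests the output, replace it by the client that first makes the server's default query and then requests the output. This changes neither quantity. So suppose that $\mathcal C$ begins with a query whose pivot is $v$.

If $v=w$, then $q(U,\mathcal C)=1$, and the expected number of trials is $F(U-w)/F(U)$ by Theorem 2.

Suppose that $v\neq w$. Let $\mathcal C'$ be the client for $U-v$ that performs one trial at $v$, quits if the trial is rejected, and otherwise continues to serve $\mathcal C$. The server $\mathcal S(U)$ runs independent copies of $\mathcal C'$ until one is accepted, and the expected number of copies is $F(U-v)/F(U)$. By Wald's identity and induction, the expected number of trials with pivot $w$ is

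$$\frac{F(U-v)}{F(U)}\cdot\frac{F(U-v-w)}{F(U-v)}\;q(U-v,\mathcal C'). \tag{5}$$

Now consider the experiment defining $q(U,\mathcal C)$. By Theorem 2, we may carry it out using $\mathcal S(U-w)$, with ideal inner servers for $U-v-w$. The pivot is again $v$.

Until success occurs, a trial of this server and its continuation behave exactly as $\mathcal C'$ does in the experiment defining $q(U-v,\mathcal C')$. Also, success can occur only in the accepted trial, because a trail that reaches $w$ has left $U-w$. Summing over trials gives

$$q(U,\mathcal C)=\frac{F(U-v-w)}{F(U-w)}\;q(U-v,\mathcal C').$$

Substituting this into (5) completes the proof. $\square$

It remains to bound $F(U-w)/F(U)$. We use the following form of Theorem 1.

**Fact 1.** *Let $W$ be a set of vertices of a digraph, and suppose that each $u\in W$ has in-degree and out-degree $k_u\ge1$. Let $L$ be the matrix indexed by $W$ with entries $L_{uv}=k_u\mathbf 1_{u=v}-\#\{\text{arcs }u\to v\}$. The number of ways to match incoming with outgoing arcs at the vertices of $W$, without forming a circuit inside $W$, is $\det L\cdot\prod_{u\in W}(k_u-1)!$.*

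To obtain this, delete the arcs with no end in $W$, and merge the vertices outside $W$ into one vertex, of out-degree $k_0$. If the resulting digraph is connected, each admissible choice extends to an Euler tour in $(k_0-1)!$ ways, and Theorem 1 and the matrix-tree theorem apply. Otherwise both sides are zero.

The next lemma is the form of Ohm's law that we need. We write $R(w,V\setminus U)$ for the effective resistance between $w$ and the set $V\setminus U$.

**Lemma 4.** *If $w\in U$ and $T'$ is uniform in $\Omega(U-w)$, then*

$$\mathbb E[x_w(T')]\ge \frac1{R(w,V\setminus U)}.$$

*Consequently $F(U-w)/F(U)\le d_w\,R(w,V\setminus U)$.*

*Proof.* Merge $V\setminus U$ into the single vertex $r$, deleting any loops that result, and put $W=U-w$. Regard each edge joining $w$ to $r$ as a strand of length one. Every $T'\in\Omega(W)$ then divides the edges into exactly $(d_w+d_r)/2$ strands, and $x_w(T')$ of them join $w$ to $r$.

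Direct each strand by an independent fair coin, and condition on the resulting orientation of the edges. The number of strands is constant, so $T'$ is conditionally uniform among the acyclic systems compatible with this orientation. These are counted by Fact 1, and in particular $\det L>0$. We prove the inequality under this conditioning.

Let $a$ be an arc entering $W$ at $u$, and let $a'$ be an arc leaving $W$ from $v$. Replace the two arcs by a single arc $v\to u$. The acyclic systems of the new digraph are those of the old digraph in which the strand starting with $a$ does not end with $a'$. The new matrix is $L-\mathbf e_v\mathbf e_u^{\mathsf T}$, whose determinant is $\det L\,\bigl(1-(L^{-1})_{uv}\bigr)$. Hence the strand starting with $a$ ends with $a'$ with probability $(L^{-1})_{uv}$.

Define $\psi(r)=1$, $\psi(w)=0$, and

$$\psi(u)=\sum_{v\in W}(L^{-1})_{uv}\,\#\{\text{arcs }v\to r\}\qquad(u\in W).$$

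A strand whose first arc has head $u$ ends at $r$ with probability $\psi(u)$. By the definition of $L$, for each $u\in W$ we have

$$\sum_{\text{arcs }u\to v}\bigl(\psi(u)-\psi(v)\bigr)=0. \tag{6}$$

Let $X^+$ and $X^-$ be the conditional expected numbers of strands from $w$ to $r$ and from $r$ to $w$, respectively. Then

$$X^-=\sum_{\text{arcs }r\to v}\bigl(1-\psi(v)\bigr),\qquad X^+-X^-=\operatorname{indeg}(r)-\operatorname{outdeg}(r).$$

Summing over all arcs $u\to v$, we obtain

$$\begin{aligned}
\sum\bigl(\psi(u)-\psi(v)\bigr)^2
&=2\sum\psi(u)\bigl(\psi(u)-\psi(v)\bigr)+\sum\bigl(\psi(v)^2-\psi(u)^2\bigr)\\
&=2X^-+\operatorname{indeg}(r)-\operatorname{outdeg}(r)\\
&=X^++X^-.
\end{aligned}$$

Here we used (6) for the first sum, and the equality of in-degrees and out-degrees on $W$ for the second.

The left side is the Dirichlet energy, in the undirected graph, of a function equal to $1$ at $r$ and $0$ at $w$. By Dirichlet's principle it is at least $1/R(w,r)$. Averaging over the orientation proves the first assertion. The second follows from (2) and (3). $\square$

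**Theorem 3.** *For each $w\ne r$, the expected number of times that EXPLORE marks $w$ is at most $d_w\,R(w,r)$.*

*Proof.* By Lemma 2, each marking of $w$ begins a trial with pivot $w$. Apply Lemmas 3 and 4 with $U=V-r$. $\square$

## 4 Generating and counting Euler tours

We now allow loops, regarding the two ends of a loop as distinct. We run the algorithm on the graph $G'$ obtained by subdividing every edge of $G$ once. This graph has no loops, and the subdivision does not change $ET(G)$, $C$ or $F(V-r)$.

We work in the word RAM model, and charge unit cost for drawing a uniform integer from a range of size $O(m)$. Such a draw can be made exactly using $O(\log m)$ fair bits in expectation.

**Theorem 4.** *For every connected undirected Eulerian multigraph $G$ and every root $r$, EXPLORE followed by REPAIR, applied to $G'$, returns an exactly uniform Euler tour of $G$ in expected time $O(m+H)$. In particular, the expected time is $O(mn)$.*

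*Proof.* Uniformity is Corollary 1.

Call the new vertices of $G'$ midpoints. When a midpoint is marked, the trail enters by one of its two edges and immediately leaves by the other. Neither edge is used again while the midpoint remains marked. Every edge of $G'$ is incident with exactly one midpoint, so the number of steps is twice the number of markings of midpoints.

Resistances between original vertices are doubled in $G'$. If $w$ is the midpoint of $uv$, then applying the triangle inequality through $u$ and through $v$, and averaging, gives

$$R_{G'}(w,r)\le 1+R(u,r)+R(v,r).$$

By Theorem 3, the expected number of steps is at most

$$4\sum_{uv\in E}\bigl(1+R(u,r)+R(v,r)\bigr)=4(m+H).$$

Each step takes constant amortised time. We keep the marked vertices on one stack and the open vertices on another, so that each closing or unmarking is charged to an earlier marking. At each vertex we keep the incident edges in an array, with the paired edges first, together with a table of their positions. Choosing $f$, adding a pair and emptying $P(v)$ then take constant time. Old vertices are never unmarked, so a single scan finds the starting vertices of all the rounds.

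In REPAIR we store, for each end edge of each current strand, the edge at its other end. We can then find the returning pairs at $v$, compute $\overline P$, make the insertions and update the table in time $O(d_v)$. Hence REPAIR takes time $O(m)$. $\square$

We turn to counting. Put $\Lambda=\log(1/F(V-r))$, so that (4) reads $\log|ET(G)|=\log C-\Lambda$. Let $\eta(b)=\sum_{j=1}^b1/j$, with $\eta(0)=0$. Using the final values of the counters in EXPLORE, define

$$Y=\sum_{v\ne r}\eta\bigl(b(v)\bigr).$$

**Theorem 5.** *For every connected undirected Eulerian multigraph,*

$$\log|ET(G)|=\log C-\mathbb E[Y],\qquad \operatorname{Var}[Y]\le\min\{2n,\Lambda\}.$$

*Proof.* Define the *record* of a run to be what remains of it after deleting every rejected trial, together with everything that happened inside that trial. The record determines the final order $v_1,v_2,\dots$ of the pivots and the sets $U_1,U_2,\dots$ of Lemma 2. The counter $b(v_j)$ is the number of rejected trials of the surviving server with pivot $v_j$.

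We claim that, conditional on the record, these counters are independent, with

$$\mathbb P[b(v_j)\ge k]=\rho_j^{\,k},\qquad \rho_j=1-\frac{F(U_j)}{F(U_{j+1})}. \tag{7}$$

We prove this by induction on $|U|$, for every client and every record that ends with an output. The trials at the first pivot are independent and identically distributed. The number of rejected trials is therefore independent of the accepted trial, and by Theorem 2 it has the distribution (7). The accepted trial is distributed as a single trial conditioned on acceptance, and acceptance is determined by the record of that trial. The induction hypothesis, applied to its inner server, proves the claim.

If $\mathbb P[b\ge k]=\rho^k$ for all $k\ge0$, then

$$\mathbb E[\eta(b)]=\sum_{k\ge1}\frac{\rho^k}{k}=\log\frac1{1-\rho},\qquad
\mathbb E[\eta(b)^2]=\sum_{k\ge1}\rho^k\Bigl(\frac{2\eta(k-1)}k+\frac1{k^2}\Bigr).$$

Since $\bigl(\sum_k\rho^k/k\bigr)^2=\sum_k2\rho^k\eta(k-1)/k$, it follows that

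$$\operatorname{Var}[\eta(b)]=\sum_{k\ge1}\frac{\rho^k}{k^2}\le\min\Bigl\{2,\ \log\frac1{1-\rho}\Bigr\}.$$

For every record, the conditional expectation of $Y$ telescopes:

$$\sum_j\log\frac{F(U_{j+1})}{F(U_j)}=\Lambda.$$

Thus $\mathbb E[Y]=\Lambda$, and the variance of $Y$ is its expected conditional variance. There are no rejections at midpoints, so fewer than $n$ vertices contribute. The bound follows. $\square$

**Theorem 6.** *Given a connected undirected Eulerian multigraph $G$ and $0<\varepsilon<1$, we can approximate $|ET(G)|$ within a factor $e^{\pm\varepsilon}$, with probability at least $3/4$, in expected time*

$$O\bigl((m+H)\,\min\{n,1+\Lambda\}\,\varepsilon^{-2}\bigr).$$

*Proof.* Run EXPLORE once to obtain a value $Y_0$, and set

$$\kappa=\bigl\lceil100\min\{n,Y_0+20\}\,\varepsilon^{-2}\bigr\rceil.$$

Let $\overline Y$ be the mean of $Y$ over $\kappa$ further independent runs, and return $Ce^{-\overline Y}$.

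We have $Y_0+20\ge\Lambda/2$ with probability at least $9/10$. This is trivial if $\Lambda\le40$, and otherwise it follows from Chebyshev's inequality and Theorem 5. Given such a value of $Y_0$, the variance of $\overline Y$ is at most $\varepsilon^2/50$. So $|\overline Y-\Lambda|\le\varepsilon/2$ with conditional probability at least $23/25$. The overall success probability exceeds $3/4$, and a margin of $\varepsilon/2$ remains for rounding.

The running time follows from Theorem 4, since $\mathbb E[Y_0]=\Lambda$ and the later runs are independent of $\kappa$. $\square$

Finally we specialise to graphs with a spectral gap. Let $\gamma=1-\mu_2$, where $1=\mu_1>\mu_2\ge\dots\ge\mu_n$ are the eigenvalues of simple random walk on $G$.

**Corollary 2.** *An exactly uniform Euler tour can be generated in expected time $O(m+n/\gamma)$. If $G$ is simple and regular, and $\gamma$ is bounded below by a positive constant, then the algorithm of Theorem 6 takes expected time $O((n^2+m\log n)\,\varepsilon^{-2})$.*

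*Proof.* We use the standard bound $R(u,v)\le\gamma^{-1}(1/d_u+1/d_v)$; see [13, Section 3]. Taking $r$ to have maximum degree gives $H\le2n/\gamma$, and the first statement follows from Theorem 4.

Now suppose that $G$ is simple and $d$-regular, with $\tau$ spanning trees. Remove the vertices of $V-r$ one at a time, and apply Lemma 4 in $G$ at each step. Each resistance $R(w,V\setminus U)$ is the principal minor of the Laplacian on $U-w$ divided by the principal minor on $U$. By the matrix-tree theorem, these resistances have product $1/\tau$. Hence

$$\Lambda\le\log\frac{d^{\,n-1}}{\tau}=\log n-\sum_{j\ge2}\log(1-\mu_j).$$

For $j\ge2$ we have $-\log(1-\mu_j)\le\mu_j+\mu_j^2/\gamma$. Also $\sum_{j\ge2}\mu_j=-1$ and $\sum_j\mu_j^2=n/d$. Therefore $\Lambda\le\log n+n/(\gamma d)$. Since $m=nd/2$, Theorem 6 gives the second statement. $\square$

For each fixed even $d\ge4$, a random $d$-regular graph has spectral gap bounded below with probability tending to one [5]. So an exactly uniform Euler tour of almost every undirected $d$-regular graph can be generated in linear expected time.
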